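# Radiative braking of a soliton in a layered potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We follow a soliton of the generalized NLS in $\mathbb R^3$ as it crosses, at a speed of order one, a small time independent potential $\epsilon V(x_1)$, which may be periodic, almost periodic or random. We prove that over times of order $\epsilon^{-2}$ its mass and velocity obey a closed dissipative system, whose coefficients are given by a Fermi golden rule. The radiated mass and energy are of order one. For random media with unbounded power spectrum we deduce that the velocity tends to zero while the mass stays positive, and that the dissipative system is valid uniformly up to times $\exp(\epsilon^{-1/5})$.

## 1. Introduction and Statement of the Main Result

### 1.1 Introduction

Our object is the equation

$$i\partial_t\psi=-\Delta\psi-\beta'(|\psi|^2)\psi+\epsilon V(x_1)\psi,\qquad x=(x_1,x_\perp)\in\mathbb R\times\mathbb R^2, \tag{1.1}$$

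with $\epsilon$ small and $V$ bounded. We take $\beta\in C^1[0,\infty)\cap C^\infty(0,\infty)$ real, with $\beta(0)=\beta'(0)=0$, and we require $F(z):=-\beta'(|z|^2)z$ to be of class $C^3$ on $\mathbb C\simeq\mathbb R^2$.

For $\epsilon=0$ there are solitons with constant mass $m$ and velocity $\mathbf v$. For $\epsilon\ne0$ a soliton is coupled to the rest of the field, and one expects it to radiate and to feel a friction. Bambusi and Maspero [BM] showed, for Schwartz potentials and speeds of order $\epsilon^{1/2}$, that this dissipation is invisible up to times $\epsilon^{-r}$, for every $r$.

Here we derive the dissipation in a regime where it governs the motion. If the speed is of order one and the medium is extended, then on the time scale $\tau=\epsilon^2t$ one has, in the limit $\epsilon\to0$,

$$\frac{dm}{d\tau}=-\frac12\Gamma(m,v),\qquad m\frac{dv}{d\tau}=-\mathcal F(m,v). \tag{1.2}$$

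The coefficients depend on $V$ only through its power spectrum. We also prove that they do not vanish identically, so no Fermi golden rule hypothesis is needed. For random media with unbounded spectrum, $v$ tends to zero and the radiation does not give back its energy for an exponentially long time.

The earlier work closest to ours falls into three groups.

The first group justifies conservative equations for the soliton [FGJS, JFGS, HZ, BM], also in slowly varying random potentials [AS]. The second uses dispersion to prove scattering, or relaxation to an equilibrium [BP, SW, GS, CM]. In both groups the radiation stays small in the energy space. This fails here: the solution leaves every small neighbourhood of the soliton manifold.

The third group concerns laws of the type (1.2). For the one dimensional cubic NLS in a random medium, such a law was found by Kivshar, Gredeskul, Sánchez and Vázquez [KGSV]. Garnier [Ga] derived it by inverse scattering under an adiabatic hypothesis, which neglects the action of the emitted waves on the soliton. For emission in optical lattices see [YSR]. For random FPUT chains, an analogous law was recently obtained from a modulation expansion and tested numerically [HMWW]. Friction has been proved for particles coupled to linear fields [BD, FGS, FG].

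To our knowledge, Theorem 1.2 is the first proof that a soliton of an autonomous NLS obeys such a law while losing a finite fraction of its mass. Our proof uses the two free directions $x_\perp$ in an essential way. It does not settle the one dimensional problem, and it does not treat the damping of a soliton trapped in a single well.

### 1.2 Main result

Write $\langle u,w\rangle=\operatorname{Re}\int u\bar w$ and $\hat g(\xi)=\int e^{-i\xi\cdot y}g(y)\,dy$. Our hypotheses on the solitons are those of [BM].

**(H1)** For $\omega$ in an open interval $\mathcal I\subset(0,\infty)$, the equation $-\Delta b+F(b)+\omega b=0$ has a smooth family of positive radial Schwartz solutions $b=b_\omega$.

**(H2)** The mass $m(\omega):=\frac12\|b_\omega\|_{L^2}^2$ satisfies $m'(\omega)>0$.

We use $m$ and $\omega$ interchangeably. For $\sigma=(\omega,\mathbf v,q,\gamma)$ put

$$(\mathcal G_\sigma u)(x):=e^{i\gamma+i\mathbf v\cdot(x-q)/2}u(x-q),\qquad \eta_\sigma:=\mathcal G_\sigma b_\omega .$$

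Then $\eta_\sigma$ solves (1.1) with $\epsilon=0$ when $\omega,\mathbf v$ are constant, $\dot q=\mathbf v$ and $\dot\gamma=\omega+|\mathbf v|^2/4$. Its momentum is $m\mathbf v$ and its energy is

$$H_{sol}(m,\mathbf v)=\mathsf e(m)+\tfrac12m|\mathbf v|^2,\qquad \mathsf e'(m)=-2\omega .$$

The linearization at $b$ is $\mathcal L=\mathcal L_0+\mathcal V$, where $\mathcal L_0=-i(-\Delta+\omega)$ and $\mathcal V=-iF'(b)$. We identify $u$ with $(u,\bar u)$, and real linear operators with their complex linear matrix extensions. Then $\mathcal L=-i\mathcal H$, with

$$\mathcal H=\mathcal H_0+\mathcal W,\qquad \mathcal H_0=\sigma_3(-\Delta+\omega),\qquad \sigma_3=\operatorname{diag}(1,-1).$$

The matrix $\sigma_3\mathcal W$ is real, symmetric, radial and $O(b^2)$. For $\omega\in\mathcal I$ we assume:

**(H3)** The kernel of $\mathcal L$ is spanned by $ib$ and $\partial_jb$, $j=1,2,3$.

**(H4)** The equations $\mathcal Hu=\pm\omega u$ have no nonzero solution with $|u|\le C\langle y\rangle^{-1}$.

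**(H5)** Zero is the only eigenvalue of $\mathcal H$.

On the potential we assume:

**(V)** $V$ is real and bounded with all its derivatives, and for every $y$ the limit $\mathsf C(y):=\lim_{\Lambda\to+\infty}\Lambda^{-1}\int_0^\Lambda V(x+y)V(x)\,dx$ exists.

The function $\mathsf C$ is smooth and positive definite. Hence $\mathsf C(y)=\int e^{iky}d\mu(k)$ for an even measure $\mu\geq 0$ with finite moments of all orders, the power spectrum of $V$.

**Remark 1.1.** Periodic and almost periodic potentials with bounded derivatives satisfy (V). So does almost every realization of an ergodic stationary process with bounded derivatives. As for (H5), the computations in [Pe] find no internal modes, in a wide interval of masses, for the cubic–quartic nonlinearity of quantum droplets. This nonlinearity belongs to our class.

We now define the coefficients of (1.2). Let $R_0(\lambda)=(\mathcal H_0-\lambda)^{-1}$, understood for real $\lambda$ as the limit from $\operatorname{Im}\lambda>0$. For $k\in\mathbb R$, $\xi\in\mathbb R^3$ and $\lambda=\omega+|\xi|^2$, set

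$$S_k:=e^{-iky_1}b\binom{1}{-1},\qquad g:=\big(1+\mathcal WR_0(\lambda)\big)^{-1}S_k,\qquad A(k,\xi):=\hat g_1(\xi). \tag{1.3}$$

The inverse exists by Lemma 3.2. The number $A(k,\xi)$ is the amplitude with which the harmonic $k$ of the medium makes the soliton emit a wave of momentum $\xi$.

For $v>0$ let $\rho_k=\sqrt{kv-\omega}$, and define a measure $\nu_{m,v}$ on the pairs $(k,\xi)$ by

$$\int a\,d\nu_{m,v}:=\frac1{8\pi^2}\int_{kv>\omega}\rho_k\int_{S^2}a(k,\rho_k\theta)\,|A(k,\rho_k\theta)|^2\,d\theta\,d\mu(k).$$

Finally,

$$\Gamma(m,v):=\int d\nu_{m,v},\qquad \mathcal F(m,v):=\int(k+\xi_1)\,d\nu_{m,v}. \tag{1.4}$$

**Theorem 1.2.** Assume (H1)–(H5) and (V). Fix $K>0$, $v_0>0$ and masses $m_-<m_0$ in $m(\mathcal I)$ such that

$$\mathsf e(m_0)+\tfrac12m_0v_0^2<\mathsf e(m_-). \tag{1.5}$$

Put $T_\epsilon:=\exp(\epsilon^{-1/5})$. There are $\epsilon_*,C>0$ such that the following holds for $0<\epsilon<\epsilon_*$ and for all data with

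$$\|\psi_0-e^{iv_0x_1/2}b_{\omega(m_0)}\|_{H^2}\le K\epsilon .$$

(i) The solution of (1.1) exists in $H^2$ on $[0,T_\epsilon]$. It has the form $\psi=\eta_{\sigma(t)}+\phi(t)$, with $\sigma$ of class $C^1$, $m(t)>m_-$, and

$$\|\phi(t)\|_{L^\infty}\le C\epsilon,\qquad \|\phi(t)\|_{H^1}\le C,\qquad \big|\|\phi(t)\|_{L^2}^2-2(m_0-m(t))\big|\le C\epsilon .$$

(ii) Every sequence of such solutions with $\epsilon\to0$ has a subsequence along which

$$(m,\mathbf v,\epsilon^2q_1)(\tau/\epsilon^2)\longrightarrow\Big(\bar m(\tau),\ \bar v(\tau)\mathbf e_1,\ \int_0^\tau\bar v\Big)$$

locally uniformly in $\tau\ge0$. Here $(\bar m,\bar v)$ is a global solution of (1.2) with initial value $(m_0,v_0)$ and $\bar v>0$.

(iii) For every $T>0$ there is $C_T$ such that, if $0\le t_1\le T\epsilon^{-2}$ and $t_1\le t\le T_\epsilon$, then

$$m(t)\le m(t_1)+C_T\epsilon^{1/20},\qquad H_{sol}(t)\le H_{sol}(t_1)+C_T\epsilon^{1/20}.$$

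**Remark 1.3.** Condition (1.5) only serves to keep the mass on the given branch of ground states. A transverse initial velocity is removed by a Galilean transformation. Subsequences are unnecessary when the solution of (1.2) is unique. By Lemma 5.2 this holds if $\mathsf C$ is of Schwartz class. For periodic $V$ it holds until the orbit meets one of the thresholds $kv=\omega$, $k\in\operatorname{supp}\mu$.

**Remark 1.4.** The measure $\nu_{m,v}$ is carried by $kv=\omega+|\xi|^2$. If $v<2\sqrt\omega$, then $k>|\xi|$ on this set, so $\mathcal F>0$ whenever $\Gamma>0$. Moreover $\Gamma$ and $\mathcal F$ vanish to infinite order at $v=0$, in agreement with the freezing of slow solitons found in [BM].

The next theorem shows that emission does take place.

**Theorem 1.5.** Assume (H1)–(H5), fix $\omega$, and let $\mathcal Z$ be the set of pairs $(k,v)$ with $k,v>0$ and $kv>\omega$ such that $A(k,\cdot)$ vanishes on the whole sphere $|\xi|=\rho_k$. For each $v$, the set $\{k:(k,v)\in\mathcal Z\}$ has no finite accumulation point. For each $k$, the same is true of $\{v:(k,v)\in\mathcal Z\}$.

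Thus, at a given mass, a periodic potential containing the harmonic $k$ gives $\Gamma>0$ at all speeds $v>\omega/k$ outside a discrete set. For random media we obtain a complete picture.

**Corollary 1.6.** In the setting of Theorem 1.2, suppose that $\mathsf C$ is of Schwartz class and that $\mu$ has unbounded support. Then the solution $(\bar m,\bar v)$ of (1.2) is unique, and $\bar m$ decreases strictly to a limit $m_\infty>m_-$. The speed $\bar v$ tends to zero, more slowly than any negative power of $\tau$. Uniformly with respect to the data,

$$\lim_{\epsilon\to0}\ \sup_{0\le t\le\exp(\epsilon^{-1/5})}\Big(|m(t)-\bar m(\epsilon^2t)|+|\mathbf v(t)-\bar v(\epsilon^2t)\mathbf e_1|\Big)=0. \tag{1.6}$$

An example is almost every realization of the alloy model $V=\sum_na_n\chi(\cdot-n)$, where $0\ne\chi\in C_c^\infty$ is real and the $a_n$ are bounded, centered, nonconstant i.i.d. variables. Since $\int_0^\infty\bar v=\infty$, the soliton crosses any slab of thickness $O(\epsilon^{-2})$ with mass larger than $m_-$. This is the length scale on which linear waves are localized in such a medium.

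### 1.3 Scheme of the proof

We measure $\phi$ in a uniformly local norm, in which it remains $O(\epsilon)$. The proof then has three steps.

First we show that the waves emitted in the past have little effect on the soliton. The medium may reflect, trap or refocus them in $x_1$. Dispersion in $x_\perp$, used for other purposes in [TV, ACD], gives only the nonintegrable rate $t^{-1}$. We combine it with the one dimensional Strichartz estimate on intervals of length $\epsilon^{-1}$. This gains a factor $\epsilon^{1/4}$ on each late dyadic time interval, for an arbitrary bounded $V$, and replaces the adiabatic hypothesis.

Next, on a time window of fixed large length, we compare the equation with its linearization at a free soliton. This identifies $\phi$ near the soliton as the retarded linear response to the medium.

Finally we compute the mass, energy and transverse momentum which this response transfers to the field, and we average along the path of the soliton. The conservation laws then give (1.2).

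Section 2 introduces the spaces and the coordinates, and Section 3 contains the linear estimates. In Section 4 we estimate the field. In Section 5 we derive (1.2), and in Section 6 we prove Theorem 1.5 and Corollary 1.6. Two auxiliary lemmas are proved in the appendices.

## 2. Adapted spaces and coordinates

We write $a\preceq b$ for $a\le Cb$. The constant is independent of $\epsilon$, of time, and of the parameters $M,L$ introduced below, unless these appear as subscripts.

For $j\in\mathbb Z^3$ let $Q_j=j+[0,1]^3$ and $|u|_{p,j}:=\|u\|_{L^p_{x_\perp}L^2_{x_1}(Q_j)}$. Define

$$\|u\|_{X^0}:=\sup_j|u|_{6,j},\qquad \|u\|_{Y^0}:=\sum_j|u|_{6/5,j},$$

$$\|u\|_{\tilde Y^0}:=\|u\|_{L^{6/5}_{x_\perp}L^2_{x_1}(\mathbb R^3)},\qquad \|u\|_{Z^0}:=\|\langle x\rangle^4u\|_{L^2}.$$

The spaces $X,Y,\tilde Y,Z$ are defined by requiring both $u$ and $\nabla u$ to lie in $X^0,Y^0,\tilde Y^0,Z^0$ respectively. The space $X^0$ is the dual of $Y^0$, and $X$-valued integrals are understood weakly.

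We have $Z\subset Y\subset\tilde Y$. For bounded $\mathbf v$, the maps $\mathcal G_\sigma^{\pm1}$ are uniformly bounded on $X$, $Y$ and $\tilde Y$.

**Lemma 2.1.** One has $\|u\|_{L^\infty}\preceq\|u\|_X\preceq\|u\|_{H^2}$. If $\|u\|_{L^\infty}\le1$, then

$$\|F(u)\|_Y\preceq\|u\|_X\|u\|_{H^1}^2,\qquad \|F(u)\|_{\tilde Y}\preceq\|u\|_X^{4/3}\|u\|_{H^1}^{5/3}.$$

*Proof.* Put $u^*=|u|+|\nabla u|$. On a cube, $|u(x)|\preceq\int u^*(y)|x-y|^{-2}dy$. The $L^2_{y_1}$ norm of $|y|^{-2}$ is $c|y_\perp|^{-3/2}$, which belongs to $L^{6/5}_{loc}(\mathbb R^2)$. This proves the first inequality. The second follows from $H^1\subset L^6$.

Since $F$ is odd and $F'(0)=0$, we have $F(u)^*\preceq|u|^2u^*$. On a cube $\|u\|_{L^\infty_{x_1}}^2\preceq\|u\|_{L^2_{x_1}}\|u\|_{H^1_{x_1}}$, and therefore

$$\|u\|^2_{L^3_{x_\perp}L^\infty_{x_1}(Q_j)}\preceq|u|_{6,j}\|u\|_{H^1(Q_j)}\preceq\|u\|_{H^1(Q_j)}^2 .$$

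Hölder's inequality gives $|F(u)^*|_{6/5,j}\preceq\|u\|_{H^1(Q_j)}^2|u^*|_{6,j}$, which we sum over $j$. For the last bound use

$$\|F(u)\|_{\tilde Y}\preceq\|u\|^2_{L^6_{x_\perp}L^\infty_{x_1}}\|u\|_{H^1},\qquad \|u\|_{L^6_{x_\perp}L^\infty_{x_1}}\le\|u\|_{L^\infty}^{2/3}\|u\|_{L^2_{x_\perp}L^\infty_{x_1}}^{1/3},$$

together with $\|u\|_{L^2_{x_\perp}L^\infty_{x_1}}\preceq\|u\|_{H^1}$. ∎

We use the usual modulation coordinates [We, FGJS]. Let $\mathcal N$ be the real span of $\partial_\omega b$, $\partial_jb$, $iy_jb$ and $ib$. Then $\mathcal L\mathcal N\subset\mathcal N$ and $\mathcal L^2\mathcal N=0$. By (H2) the form $\langle i\cdot,\cdot\rangle$ is nondegenerate on $\mathcal N$. The symplectic projector $P=P_\omega$ onto $\mathcal N$ commutes with $\mathcal L$, and we put $\Pi=1-P$. Both $P$ and $\mathcal V$ map $X$ into $Z$.

We write

$$\psi=\eta_\sigma+\phi,\qquad \phi=\mathcal G_\sigma u,\qquad P_\omega u=0. \tag{2.1}$$

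The last condition consists of eight pairings with Schwartz functions. Its Jacobian in $\sigma$ is invertible when $\|\phi\|_{L^\infty}$ is small. By the implicit function theorem, (2.1) holds at $t=0$ with $\|\phi(0)\|_{H^2}\preceq\epsilon$ and with $\sigma(0)$ within $O(\epsilon)$ of $(\omega(m_0),v_0\mathbf e_1,0,0)$. It persists, with $\sigma\in C^1$, as long as $\|\phi\|_{L^\infty}$ is small and $\omega,\mathbf v$ stay in a compact set.

The $H^2$ solution itself continues as long as it is bounded, because $\|F(\psi)\|_{H^2}\le C(\|\psi\|_{L^\infty})\|\psi\|_{H^2}$.

Fix a compact interval $\mathcal I_0\subset\mathcal I$ such that $[m_-,m_0]$ lies in the interior of $m(\mathcal I_0)$. Put $v_+^2=1+m_0v_0^2/m_-$. Our inductive assumption is that, on some interval $[0,T_*]$ with $T_*\le T_\epsilon$,

$$\omega(t)\in\mathcal I_0,\qquad |\mathbf v(t)|\le v_+,\qquad \|\phi(t)\|_X\le M\epsilon . \tag{2.2}$$

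Here $M\ge1$ will be chosen later, and $\epsilon$ is small depending on $M$.

Let $H_\epsilon=-\Delta+\epsilon V$. We label the conserved quantities of (1.1) by their symbols $a\in\{1,\xi_2,\xi_3,|\xi|^2\}$:

$$I_1(\psi)=\|\psi\|_{L^2}^2,\qquad I_{\xi_j}(\psi)=\langle-i\partial_j\psi,\psi\rangle,\qquad I_{|\xi|^2}(\psi)=\langle H_\epsilon\psi,\psi\rangle-\int\beta(|\psi|^2).$$

Their values on a soliton, at $\epsilon=0$, are $I_a^{sol}=2m$, $mv_j$ and $H_{sol}$. For a function $W$ of $y_1$ put $f[W]:=\Pi(-iWb)$. Finally let $V_q(y_1)=V(q_1+y_1)$.

**Lemma 2.2.** Assume (2.2). Then

$$I_a(\psi_0)=I_a^{sol}(t)+I_a(\phi(t))+O_M(\epsilon), \tag{2.3}$$

and $m_-<m\le m_0+O_M(\epsilon)$, $|\mathbf v|<v_+$, $\|\phi\|_{H^1}\preceq1$. Moreover

$$|\dot\omega|+|\dot{\mathbf v}|+|\dot q-\mathbf v|+\big|\dot\gamma-\omega-|\mathbf v|^2/4\big|\preceq\epsilon, \tag{2.4}$$

and

$$\dot\phi=-iH_\epsilon\phi-iF(\phi)+G,\qquad \big\|G-\mathcal G_\sigma(\mathcal Vu+\epsilon f[V_q])\big\|_Y\preceq_M\epsilon^2. \tag{2.5}$$

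In particular $\|F(\phi)\|_Y+\|G\|_Y\preceq M\epsilon$ and $\|F(\phi)\|_{\tilde Y}\preceq_M\epsilon^{4/3}$.

*Proof.* Every mixed term in $I_a(\eta_\sigma+\phi)$ contains a Schwartz factor and is $O(\|\phi\|_X)$. This gives (2.3). Taking $a=1$ yields the upper bound on $m$ and a bound on $\|\phi\|_{L^2}$. Taking $a=|\xi|^2$ then gives

$$H_{sol}(t)+\|\nabla\phi\|^2_{L^2}=H_{sol}(0)+O_M(\epsilon).$$

Since $\mathsf e$ is decreasing, (1.5) gives the other bounds on $m$, $\mathbf v$ and $\phi$.

Next, $\partial_t\eta_\sigma+i(-\Delta\eta_\sigma+F(\eta_\sigma))=\mathcal G_\sigma\mathbf n$, where

$$\mathbf n=\dot\omega\,\partial_\omega b-(\dot q-\mathbf v)\cdot\nabla b+\tfrac i2\dot{\mathbf v}\cdot y\,b+i\big(\dot\gamma-\omega-\tfrac12\mathbf v\cdot\dot q+\tfrac14|\mathbf v|^2\big)b\ \in\mathcal N .$$

Hence the equation in (2.5) holds with

$$G=\mathcal G_\sigma(\mathcal Vu-i\epsilon V_qb-\mathbf n)-iN,\qquad N=F(\eta_\sigma+\phi)-F(\eta_\sigma)-F'(\eta_\sigma)\phi-F(\phi).$$

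Since $F\in C^3$, we have $N^*\preceq\eta_\sigma^*|\phi|\phi^*$, and so $\|N\|_Y\preceq\|\phi\|_X^2$. Differentiating $P_\omega u=0$ and using $P\mathcal Lu=0$, we get

$$\mathbf n=P(-i\epsilon V_qb)+O\big((|\mathbf n|+\epsilon+\|u\|_{L^\infty})\|u\|_{L^\infty}\big)$$

in the finite dimensional space $\mathcal N$. This proves (2.4) and (2.5). The last assertion follows from (2.5) and Lemma 2.1. ∎

## 3. The linear flows

Put $\zeta(s):=\langle s\rangle^{-1/4}+\epsilon^{1/20}$.

**Proposition 3.1.** For small $\epsilon$ and $0\le s\le t\le T_\epsilon$ one has

$$\|e^{-itH_\epsilon}g\|_X\preceq t^{-2/3}\|g\|_{\tilde Y},\qquad \|(e^{-itH_\epsilon}-e^{it\Delta})g\|_X\preceq\epsilon t^{1/3}\|g\|_{\tilde Y}, \tag{3.1}$$

$$\|e^{-itH_\epsilon}g\|_{L^\infty_tX}+\|e^{-itH_\epsilon}g\|_{L^3_tX}\preceq\|g\|_{H^2}, \tag{3.2}$$

$$\int_s^{T_\epsilon}\|e^{-it'H_\epsilon}g\|_X\,dt'\preceq\zeta(s)\|g\|_Y, \tag{3.3}$$

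$$\Big\|\int_0^{t-s}e^{-i(t-t')H_\epsilon}G(t')\,dt'\Big\|_X\preceq\zeta(s)\sup_{t'\le t-s}\|G(t')\|_Y. \tag{3.4}$$

*Proof.* We first work without derivatives. Let $\mathsf h=-\partial_1^2+V_1(x_1)$, where $V_1$ is any real potential with $|V_1|\preceq\epsilon$, and let $H=-\Delta_\perp+\mathsf h$.

The group $e^{-it\mathsf h}$ is unitary on $L^2_{x_1}$. The dispersive and Strichartz estimates in $\mathbb R^2$, for $L^2_{x_1}$-valued functions, therefore give

$$\|e^{-itH}g\|_{X^0}\preceq|t|^{-2/3}\|g\|_{\tilde Y^0},\qquad \|e^{-itH}g\|_{L^3_tX^0}\preceq\|g\|_{L^2}. \tag{3.5}$$

On an interval $J$ of length at most $\epsilon^{-1}$, treat $V_1e^{-it\mathsf h}\varphi$ as a source in $L^1_tL^2_{x_1}$. The free one dimensional Strichartz estimate gives $\|e^{-it\mathsf h}\varphi\|_{L^4(J;L^\infty)}\preceq\|\varphi\|_{L^2}$. Summing over such intervals and using Hölder's inequality, we find

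$$\int_s^{2s}\|e^{-it\mathsf h}\varphi\|_{L^\infty}\frac{dt}t\preceq(s^{-1}+\epsilon)^{1/4}\|\varphi\|_{L^2}.$$

On the other hand, the kernel of $e^{it\Delta_\perp}$ gives

$$\|e^{-itH}g\|_{L^\infty}\le\frac1{4\pi|t|}\int_{\mathbb R^2}\|e^{-it\mathsf h}g(\cdot,x_\perp)\|_{L^\infty}\,dx_\perp ,$$

and $\|g\|_{L^1_{x_\perp}L^2_{x_1}}\le\|g\|_{Y^0}$.

We sum over the dyadic intervals up to $T_\epsilon$, noting that $\epsilon^{1/4}\log T_\epsilon=\epsilon^{1/20}$. For $t\le1$ we use (3.5). The argument works for both signs of time, so

$$\int_s^{T_\epsilon}\|e^{\pm itH}g\|_{X^0}\,dt\preceq\zeta(s)\|g\|_{Y^0}. \tag{3.6}$$

Pairing the integral in (3.4) with $g\in Y^0$ and applying (3.6) to $g$, we obtain (3.4) with $X^0,Y^0$ in place of $X,Y$.

We now add one derivative. The gradient $\nabla_\perp$ commutes with $H_\epsilon$. For $\partial_1$ we use a Darboux factorization. The contraction principle gives a solution $r=O(\epsilon)$ of

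$$r(x)=\int_x^\infty e^{-2(y-x)}\big(\epsilon V-r^2\big)(y)\,dy .$$

It satisfies $2r+r^2-r'=\epsilon V$, so $r'=O(\epsilon)$. With $D=\partial_1+1+r$ we have

$$D^*D=1-\partial_1^2+\epsilon V,\qquad DD^*=1-\partial_1^2+\epsilon V+2r' .$$

Therefore $De^{-itH_\epsilon}=e^{-itH}D$, with $V_1=\epsilon V+2r'$. In the norms of $X,Y,\tilde Y$ one may replace $\partial_1$ by $D$. This proves (3.3), (3.4), the first bound in (3.1) and the $L^3_t$ bound in (3.2).

The $L^\infty_t$ bound holds because $e^{-itH_\epsilon}$ is uniformly bounded on $H^2$. Finally, for $V_1=\epsilon V$, Duhamel's formula shows that $e^{-it\mathsf h}-e^{it\partial_1^2}$ has norm $O(\epsilon t)$ on $L^2(\mathbb R)$ and on $H^1(\mathbb R)$. Composing with $e^{it\Delta_\perp}$ gives the second bound in (3.1). ∎

For the linearization it is convenient to damp the directions in $\mathcal N$. Set

$$\tilde{\mathcal V}:=\mathcal V-P,\qquad E_0(t):=e^{t\mathcal L_0},\qquad E_\omega(t):=e^{t(\mathcal L_0+\tilde{\mathcal V})}.$$

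On the range of $\Pi$, $E_\omega(t)$ coincides with $e^{t\mathcal L}$.

**Lemma 3.2.** (a) For $\operatorname{Im}\lambda\ge0$, $\lambda\neq0$, the operator $1+\mathcal WR_0(\lambda)$ is invertible on $Z^0$. The amplitude $A(k,\rho\theta)$ and its first derivatives in $\omega,k,\rho$ are continuous and bounded for $\omega\in\mathcal I_0$, $k\in\mathbb R$, $\rho\ge0$, $\theta\in S^2$.

(b) There is $d\in L^1(0,\infty)$ such that $\|E_\omega(t)\|_{Z\to X}\le d(t)$ for all $\omega\in\mathcal I_0$. Moreover $\int_0^\infty\|E_\omega(t)-E_{\omega'}(t)\|_{Z\to X}\,dt\to0$ as $\omega'\to\omega$.

This is a version of the known local decay for the linearized NLS. It is proved in Appendix A.

## 4. Estimates of the field

The retarded response of a free soliton to the medium is

$$U(q_1,\omega,v_1):=\int_0^\infty E_\omega(s)\,f\big[V_q(\cdot-v_1s)\big]\,ds . \tag{4.1}$$

By Lemma 3.2, $\|U\|_X\preceq1$. We write $U(t)$ for its value at the parameters $\sigma(t)$. We also put

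$$w_0(t):=e^{-itH_\epsilon}\phi(0),\qquad J(t):=\|w_0(t)\|_X+\int_0^td(s)\|w_0(t-s)\|_X\,ds,$$

$$\alpha(L):=L^{-1/4}+\int_0^Ld(s)\langle L-s\rangle^{-1/4}ds .$$

By (3.2), $\|J\|_{L^\infty}+\|J\|_{L^3}\preceq\epsilon$. By dominated convergence, $\alpha(L)\to0$ as $L\to\infty$.

**Lemma 4.1.** Assume (2.2) and let $L\ge1$. For $0\le t\le T_*$,

$$\|u(t)-\epsilon U(t)\|_X\preceq J(t)+\epsilon\int_{\min(t,L)}^\infty d(s)\,ds+M\epsilon\big(\alpha(L)+\epsilon^{1/20}\big)+C_{L,M}\,\epsilon^{4/3}. \tag{4.2}$$

*Proof.* Fix $t$, put $t_0=\max(t-L,0)$, and let $t'\in[t_0,t]$.

*The waves emitted before $t_0$.* Let

$$w(t'):=e^{-i(t'-t_0)H_\epsilon}\phi(t_0)=w_0(t')+\int_0^{t_0}e^{-i(t'-s)H_\epsilon}\big(G-iF(\phi)\big)(s)\,ds .$$

By (3.4) and Lemma 2.2,

$$\|w(t')-w_0(t')\|_X\preceq M\epsilon\,\zeta(t'-t_0). \tag{4.3}$$

The left side vanishes if $t_0=0$.

*Freezing the parameters.* Let $\bar\sigma(t')$ be the free soliton motion with $\bar\sigma(t)=\sigma(t)$, and put $\bar u=\mathcal G_{\bar\sigma}^{-1}\phi$. By (2.4), $|\sigma-\bar\sigma|\preceq_L\epsilon$ on $[t_0,t]$.

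Since $Pu=0$, we may replace $\mathcal V$ by $\tilde{\mathcal V}$ in (2.5). The operator $\mathcal G_\sigma\tilde{\mathcal V}\mathcal G_\sigma^{-1}$ is $-iF'(\eta_\sigma)$ plus a finite rank operator with Schwartz kernel. It is therefore Lipschitz in $\sigma$ as an operator from $X$ to $Y$. The vector $\mathcal G_\sigma f[V_q]\in Y$ is Lipschitz too. Hence

$$\big\|G-\mathcal G_{\bar\sigma}(\tilde{\mathcal V}\bar u+\epsilon f[V_{\bar q}])\big\|_Y\preceq_{L,M}\epsilon^2,$$

where $\tilde{\mathcal V}$ and $f$ are now taken at the frequency $\omega=\omega(t)$.

Insert this into Duhamel's formula on $[t_0,t']$. By (3.1), this error and the term $F(\phi)$ contribute $O_{L,M}(\epsilon^{4/3})$ in $X$. In the remaining integral, (3.1) allows us to replace $H_\epsilon$ by $-\Delta$ at the cost $O_{L,M}(\epsilon^2)$. By Galilean invariance,

$$\mathcal G_{\bar\sigma(t')}^{-1}e^{i(t'-s)\Delta}\mathcal G_{\bar\sigma(s)}=E_0(t'-s).$$

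We conclude that

$$\bar u(t')=\varpi(t')+\int_{t_0}^{t'}E_0(t'-s)\big(\tilde{\mathcal V}\bar u+\epsilon f[V_{\bar q}]\big)(s)\,ds,\qquad \|\varpi-\mathcal G_{\bar\sigma}^{-1}w\|_X\preceq_{L,M}\epsilon^{4/3}.$$

*Solving the frozen equation.* The function $z=\bar u-\varpi$ is the mild $H^1$ solution of

$$\dot z=(\mathcal L_0+\tilde{\mathcal V})z+\tilde{\mathcal V}\varpi+\epsilon f[V_{\bar q}],\qquad z(t_0)=0 .$$

Since $\bar u(t)=u(t)$ and $\bar q_1(t-s)=q_1(t)-v_1(t)s$, this gives

$$u(t)=\varpi(t)+\int_0^{t-t_0}E_\omega(s)\,\tilde{\mathcal V}\varpi(t-s)\,ds+\epsilon\int_0^{t-t_0}E_\omega(s)\,f[V_q(\cdot-v_1s)]\,ds .$$

Now (4.2) follows from Lemma 3.2(b) and (4.3). ∎

**Proposition 4.2.** For a suitable $M$ and small $\epsilon$, (2.2) holds on $[0,T_\epsilon]$. Moreover, for every $T>0$,

$$\lim_{\epsilon\to0}\ \epsilon\int_0^{T/\epsilon^2}\|u(t)-\epsilon U(t)\|_X\,dt=0 . \tag{4.4}$$

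*Proof.* By (4.2) there is $C_1\geq1$, independent of $L$ and $M$, such that

$$\|\phi(t)\|_X\le C_1\epsilon+C_1M\epsilon\big(\alpha(L)+\epsilon^{1/20}\big)+C_{L,M}\epsilon^{4/3}.$$

We may assume that $\|\phi(0)\|_X\le C_1\epsilon$. Choose $M=4C_1$, then $L$ with $C_1\alpha(L)\le1/8$, and then $\epsilon$ small. The right side is at most $M\epsilon/2$. Lemma 2.2 improves the other two inequalities in (2.2). Since $\phi$ is continuous with values in $X$, a continuity argument gives $T_*=T_\epsilon$.

With $M$ now fixed, (4.2) holds for every $L$. By Hölder's inequality, $\epsilon\int_0^{T/\epsilon^2}J\,dt\preceq T^{2/3}\epsilon^{2/3}$. So the upper limit in (4.4) is at most $CT\big(\alpha(L)+\int_L^\infty d\big)$. Letting $L\to\infty$ finishes the proof. ∎

## 5. The effective equations

From now on $M$ is fixed. For $a\in\{1,\xi_2,\xi_3,|\xi|^2\}$ define the flux

$$\mathcal Q_a(q_1,\omega,\mathbf v):=2\big\langle a(-i\nabla+\mathbf v/2)\,U,\ \mathcal VU+f[V_q]\big\rangle .$$

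For $a=|\xi|^2$, one derivative is placed on each factor. The pairing is then bounded on $X\times Y$ for all four symbols.

**Lemma 5.1.** For $\omega\in\mathcal I_0$ and $|\mathbf v|\le v_+$, the function $\mathcal Q_a$ is bounded, and it is continuous in $(\omega,\mathbf v)$ uniformly in $q_1$. If $v_1>0$, then

$$\lim_{\Lambda\to\infty}\frac1\Lambda\int_0^\Lambda\mathcal Q_a\,dq_1=\int a(\xi+\mathbf v/2)\,d\nu_{m,v_1}. \tag{5.1}$$

The proof is in Appendix B.

**Lemma 5.2.** On $m(\mathcal I_0)\times(0,v_+]$ the functions $\Gamma,\mathcal F$ are continuous, and they are $O(v^N)$ for every $N$. They are $C^1$ if $\mathsf C$ is of Schwartz class. If $V$ is periodic, they are $C^1$ away from the thresholds.

*Proof.* By Lemma 3.2(a), $\Gamma+|\mathcal F|\preceq\int_{k>\omega/v}(1+k)^2d\mu$. Since $\mu$ has all moments, this is $O(v^N)$, and dominated convergence gives continuity.

If $\mathsf C$ is Schwartz, then $d\mu=\mathsf S(k)dk$ with $\mathsf S$ Schwartz. Changing variable to $\rho$, we get

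$$\Gamma=\frac1{4\pi^2v}\int_0^\infty\rho^2\,\mathsf S(k)\int_{S^2}|A(k,\rho\theta)|^2d\theta\,d\rho,\qquad k=\frac{\omega+\rho^2}v,$$

and similarly for $\mathcal F$. Lemma 3.2(a) allows us to differentiate under the integral. In the periodic case we differentiate term by term the rapidly convergent sum over the harmonics. ∎

*Proof of Theorem 1.2.* Part (i) follows from Proposition 4.2 and Lemmas 2.1 and 2.2.

*Part (ii).* The flow of $\dot\phi=-iH_\epsilon\phi-iF(\phi)$ conserves $I_a$. Therefore (2.5) gives $\frac d{dt}I_a(\phi)=dI_a(\phi)G$. For $a=|\xi|^2$, the terms $\langle\epsilon V\phi,G\rangle$ and $\langle F(\phi),G\rangle$ are $O(\epsilon^3)$. Using (2.5) again, we get

$$\frac d{dt}I_a(\phi)=\epsilon^2\mathcal Q_a(q_1,\omega,\mathbf v)+O\big(\epsilon\|u-\epsilon U\|_X+\epsilon^3\big). \tag{5.2}$$

The right side is $O(\epsilon^2)$. By (2.3), the quantities $m$, $mv_2$, $mv_3$ and $H_{sol}$ are thus uniformly Lipschitz functions of $\tau=\epsilon^2t$, up to errors $O(\epsilon)$. Along a subsequence they converge locally uniformly, and then so does $v_1^2$.

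Let $\tau_*\in(0,\infty]$ be the first zero of the limit of $v_1^2$. On $[0,\tau_*)$ we have $(m,\mathbf v)\to(\bar m,\bar{\mathbf v})$ locally uniformly, with $\bar v:=\bar v_1>0$. By (2.4), $\epsilon^2q_1\to\int_0^\tau\bar v$.

Let $T<\tau_*$, and integrate (5.2) over $[0,T/\epsilon^2]$. The error tends to zero by (4.4).

For the main term, divide $[0,T]$ into short intervals $[\tau',\tau'']$. On each of them, freeze $(\omega,\mathbf v)$ in $\mathcal Q_a$ and replace $dt$ by $dq_1/\bar v(\tau')$. By Lemma 5.1 and (2.4), the total error is small when the intervals are short and $\epsilon$ is small. The variable $q_1$ runs over an interval with endpoints

$$\epsilon^{-2}\Big(\int_0^{\tau'}\bar v+o(1)\Big)\quad\text{and}\quad\epsilon^{-2}\Big(\int_0^{\tau''}\bar v+o(1)\Big),$$

so (5.1) applies. Let $\epsilon\to0$ and then refine the partition. Together with (2.3), this gives

$$\frac d{d\tau}I_a^{sol}(\bar m,\bar{\mathbf v})=-\int a(\xi+\bar{\mathbf v}/2)\,d\nu_{\bar m,\bar v}. \tag{5.3}$$

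The choice $a=1$ gives the first equation of (1.2). The measure $\nu$ is invariant under rotations of $\xi$ about $\mathbf e_1$. Hence the choices $a=\xi_2,\xi_3$ show that $\bar v_2,\bar v_3$ are constant, and therefore zero. The choice $a=|\xi|^2$ then gives

$$\Big(\omega-\frac{\bar v^2}4\Big)\Gamma+\bar m\bar v\frac{d\bar v}{d\tau}=-\int\Big(|\xi|^2+\bar v\xi_1+\frac{\bar v^2}4\Big)d\nu .$$

Since $|\xi|^2+\omega=k\bar v$ on the support of $\nu$, this is the second equation of (1.2). By Lemma 5.2, $|d\bar v/d\tau|\preceq\bar v$, so $\tau_*=\infty$.

*Part (iii).* For $t\ge t_1$ write $\phi=w_0+w_1+z$, where

$$w_1(t)=\int_0^{t_1}e^{-i(t-s)H_\epsilon}\mathcal S(s)\,ds,\qquad z(t)=\int_{t_1}^te^{-i(t-s)H_\epsilon}\mathcal S(s)\,ds,\qquad \mathcal S=G-iF(\phi).$$

Recall that $\|\mathcal S\|_Y\preceq\epsilon$. The functions $\phi$ and $w_0+w_1=e^{-i(t-t_1)H_\epsilon}\phi(t_1)$ are bounded in $H^1$, hence so is $z$.

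Let $B$ be either $1$ or $H_\epsilon$. Then

$$\langle B\phi,\phi\rangle(t)-\langle B\phi,\phi\rangle(t_1)=\langle Bz,z\rangle+2\langle Bw_0,z\rangle+2\langle Bw_1,z\rangle .$$

The first term on the right is at least $-C\epsilon$, and the second is $O(\epsilon)$. The third equals $2\int_{t_1}^t\langle Bw_1(s),\mathcal S(s)\rangle ds$. By (3.3) it is bounded by a constant times

$$\epsilon\int_{t_1}^{T_\epsilon}\|w_1\|_X\,ds\preceq\epsilon^2\int_0^{t_1}\zeta(t_1-s)\,ds\preceq T^{3/4}\epsilon^{1/2}+T\epsilon^{1/20}.$$

Finally $\int\beta(|\phi|^2)=O(\epsilon^2)$, so (2.3) gives (iii). ∎

## 6. Nonvanishing of the friction

We continue the amplitude analytically until it meets a pole produced by the tail of the ground state. This is in the spirit of the pole arguments of scattering theory.

*Proof of Theorem 1.5.* Put $\kappa=\sqrt\omega$ and $r=|y|$. The function $rb(r)$ is a nonzero decaying solution of $-u''+(\omega-\beta'(b^2))u=0$, and $\beta'(b^2)$ decays rapidly. Therefore $re^{\kappa r}b$ has a nonzero limit as $r\to\infty$. In particular $\mathcal W=O(e^{-2\kappa r})$ and $b^\sharp:=-F(b)=O(e^{-3\kappa r})$.

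From $b=(-\Delta+\omega)^{-1}b^\sharp$ we obtain

$$\hat b(\xi)=\frac{\widehat{b^\sharp}(\xi)}{\xi\cdot\xi+\omega},\qquad c:=\widehat{b^\sharp}(i\kappa\theta)=4\pi\lim_{r\to\infty}re^{\kappa r}b\ne0\quad(\theta\in S^2). \tag{6.1}$$

By (1.3), with $\lambda=\omega+\rho^2$,

$$A(k,\rho\theta)=\hat b(\rho\theta+k\mathbf e_1)-\widehat{(\mathcal W\Phi)_1}(\rho\theta),\qquad \Phi:=R_0(\lambda)g. \tag{6.2}$$

Consider the set $\Omega=\{\operatorname{Re}\rho\ge0,\ 0\le\operatorname{Im}\rho<\kappa\}$, on which $\operatorname{Im}\lambda\ge0$ and $\lambda\ne0$. The kernel of $R_0$ is

$$\frac1{4\pi|y-y'|}\operatorname{diag}\Big(e^{i\rho|y-y'|},\,-e^{-\sqrt{2\omega+\rho^2}\,|y-y'|}\Big). \tag{6.3}$$

Thus $\mathcal WR_0$ is a compact operator on $e^{-\kappa r/2}L^2$, analytic in $\rho$ near $\Omega$. By Lemma 3.2(a), $1+\mathcal WR_0$ is injective on this space, hence invertible, for $\rho\in\Omega$. So (6.2) is analytic in $(k,\rho)$ near $\mathbb R\times\Omega$.

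When $\lambda$ is not in the spectrum of $\mathcal H$, we have $\Phi=(\mathcal H-\lambda)^{-1}S_k$. In that case the last term of (6.2) is $O(\|\Phi\|_{L^2})$ for $\rho\in\Omega$.

*Fixed $k$.* Take $\theta=-\mathbf e_1$, and let $\rho\to k+i\kappa$ within $\Omega$. Then $\lambda\to k^2+2ik\kappa$, which is in the resolvent set by (H5). The last term of (6.2) stays bounded, while the first blows up by (6.1). Thus $A(k,-\rho\mathbf e_1)$ is not identically zero, and its zeros in $[0,\infty)$ are isolated.

*Fixed $v$.* Put $k=\lambda/v$, and consider

$$A_2(\rho):=\int_{S^2}A(k,\rho\theta)\,(3\theta_1^2-1)\,d\theta .$$

This function is analytic near the connected set $[0,\infty)\cup i[0,\kappa)$, on which $k$ is real. Let $\rho=is$ with $s\uparrow\kappa$, so that $\lambda\downarrow0$ and $k\downarrow0$.

The last term of (6.2) contributes to $A_2$ only through the component of $\Phi$ of angular momentum $2$. On that sector $\mathcal H$ is invertible by (H3), so this contribution stays bounded. In the first term, the denominator in (6.1) is

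$$(\rho\theta+k\mathbf e_1)\cdot(\rho\theta+k\mathbf e_1)+\omega=k\,(v+2is\theta_1+k).$$

Therefore

$$kA_2(is)\longrightarrow2\pi c\int_{-1}^1\frac{3x^2-1}{v+2i\kappa x}\,dx=2\pi cv\int_{-1}^1\frac{3x^2-1}{v^2+4\kappa^2x^2}\,dx .$$

The last integral is negative. Indeed $3x^2-1$ has mean zero and increases with $x^2$, while the other factor decreases strictly. So $A_2\not\equiv0$, and its zeros in $[0,\infty)$ are isolated. ∎

*Proof of Corollary 1.6.* Uniqueness follows from Lemma 5.2. Consequently the whole family converges in Theorem 1.2(ii), uniformly with respect to the data.

The density of $\mu$ is continuous, and it is positive on intervals arbitrarily far out. By Theorem 1.5, $\Gamma(m,v)>0$ for all $v>0$.

By (5.3), $\bar m$ decreases strictly and $H_{sol}$ does not increase. Both are bounded, so $(\bar m,\bar v)$ has a limit $(m_\infty,v_\infty)$, and $m_\infty>m_-$ by (1.5). Since $\int_0^\infty\Gamma\,d\tau<\infty$ and $\Gamma$ is continuous, $v_\infty=0$. The bound $|d\bar v/d\tau|\le C_N\bar v^{N+1}$ gives $\bar v\ge c_N\langle\tau\rangle^{-1/N}$ for every $N$.

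It remains to prove (1.6) beyond the time $t_1=T\epsilon^{-2}$. For $t_1\le t\le T_\epsilon$, Theorem 1.2(iii) gives $m(t)\le m(t_1)+o(1)$ and

$$\mathsf e(m(t))-\mathsf e(m(t_1))+\tfrac12m(t)|\mathbf v(t)|^2\le\tfrac12m(t_1)|\mathbf v(t_1)|^2+o(1).$$

Since $\mathsf e'=-2\omega$ is negative and bounded away from zero, it follows that

$$|m(t)-m(t_1)|+|\mathbf v(t)|^2\preceq\bar v(T)^2+o(1),$$

with an implicit constant independent of $T$. Let $\epsilon\to0$ and then $T\to\infty$. ∎

## Appendix A. Proof of Lemma 3.2

*Injectivity.* Let $\operatorname{Im}\lambda\ge0$, $g\in Z^0$ and $u=R_0(\lambda)g$. Suppose that $g=-\mathcal Wu$, so that $\mathcal Hu=\lambda u$. We claim that $u\in L^2$.

This is clear off the essential spectrum. At $\lambda=\pm\omega$ we have $|u|\preceq\langle y\rangle^{-1}$, so $u=0$ by (H4). Let $\lambda>\omega$, the case $\lambda<-\omega$ being symmetric. The number $\int\sigma_3g\cdot\bar u$ is real, because $\sigma_3\mathcal W$ is symmetric. Its imaginary part is a nonzero multiple of the integral of $|\hat g_1|^2$ over the sphere $|\xi|^2=\lambda-\omega$. So the $C^1$ function $\hat g_1$ vanishes on this sphere, and $u\in L^2$.

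By (H5), $u=0$ unless $\lambda=0$. In the latter case $u=Pu$ by (H3).

Suppose next that $g=-(\mathcal W-iP)u$. Then $(\mathcal H-i-\lambda)Pu=0$. Since $\mathcal H$ is nilpotent on the range of $P$ and $\lambda\ne-i$, we get $Pu=0$. The preceding argument now gives $u=0$, also for $\lambda=0$.

The operators $\mathcal WR_0$ on $Z^0$ and $(\mathcal W-iP)R_0$ on $Z$ are compact. The Fredholm alternative gives the invertibility in (a). It also shows that

$$1+(\mathcal W-iP)R_0(\lambda)\ \text{ is invertible on } Z \text{ for all }\operatorname{Im}\lambda\ge0. \tag{A.1}$$

*Part (a).* By (6.3), the operator $\mathcal WR_0(\omega+\rho^2)$ on $Z^0$ is $C^1$ in $(\omega,\rho)$, with derivatives bounded in Hilbert–Schmidt norm. Its norm tends to zero as $\rho\to\infty$, by Agmon's estimate [Ag]

$$\|\langle y\rangle^{-1}(-\Delta-\rho^2-i0)^{-1}\langle y\rangle^{-1}\|_{L^2\to L^2}\preceq\rho^{-1}\qquad(\rho\ge1).$$

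So the inverse in (1.3) and its first derivatives are uniformly bounded. The same holds for $S_k$ and its derivatives in $k$ and $\omega$. Since $\|\langle y\rangle g\|_{L^1}\preceq\|g\|_{Z^0}$, part (a) follows.

*Part (b).* We use a Wiener algebra argument, as in [Be]. The operator valued Paley–Wiener lemma [Gr], [Pr, Theorem 0.7] states the following. Let $\mathcal K\in L^1(\mathbb R_+;\mathcal B(Z))$, with $Z$ a complex Banach space, and suppose that $1-\int_0^\infty e^{i\lambda t}\mathcal K(t)dt$ is invertible for all $\operatorname{Im}\lambda\ge0$. Then there is $\mathcal R\in L^1(\mathbb R_+;\mathcal B(Z))$ with

$$\mathcal R=\mathcal K+\mathcal K*\mathcal R=\mathcal K+\mathcal R*\mathcal K .$$

Take $\mathcal K_\omega(t)=\tilde{\mathcal V}E_0(t)$. By (3.5) and the free $L^1\to L^\infty$ estimate,

$$\|E_0(t)\|_{Z\to X}+\|\mathcal K_\omega(t)\|_{Z\to Z}\preceq d_0(t):=\min(t^{-2/3},t^{-3/2}).$$

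The explicit kernel of $E_0$ shows that $\mathcal K_\omega(t)$ is norm continuous in $(\omega,t)$ for $t>0$. Its transform is $-(\mathcal W-iP)R_0(\lambda)$, so the lemma applies by (A.1). Duhamel's formula then gives

$$\tilde{\mathcal V}E_\omega=\mathcal R_\omega,\qquad E_\omega=E_0+E_0*\mathcal R_\omega .$$

Fix $\omega_*$. By dominated convergence, $\sup_{|\omega-\omega_*|\le\delta}\|\mathcal K_\omega(t)-\mathcal K_{\omega_*}(t)\|$ tends to zero in $L^1_t$ as $\delta\to0$. For small $\delta$ we can therefore expand $(1-\mathcal K_\omega)^{-1}$ in a Neumann series around $(1-\mathcal K_{\omega_*})^{-1}$ in the convolution algebra. This gives a common integrable majorant for $\|\mathcal R_\omega(t)\|$ near $\omega_*$, and the continuity of $\omega\mapsto\mathcal R_\omega\in L^1$. A finite covering of $\mathcal I_0$ completes the proof. ∎

## Appendix B. Proof of Lemma 5.1

Boundedness and continuity follow from Lemma 3.2(b), since $V$ has bounded derivatives.

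*Reduction to harmonics.* For a complex valued function $W$ of $y_1$, use the matrix notation and set

$$f[W]=-i\Pi\Big(Wb\binom1{-1}\Big),\qquad U[W]=\int_0^\infty E_\omega(s)f[W(\cdot-v_1s)]\,ds,\qquad p[W]=\mathcal VU[W]+f[W].$$

These maps are complex linear. Define the sesquilinear form

$$\mathcal B(W,W')=2\int a(-i\nabla+\mathbf v/2)\,U_1[W]\ \overline{p_1[W']}\,dy .$$

Then $\mathcal Q_a=\operatorname{Re}\mathcal B(V_q,V_q)$, and $|\mathcal B(W,W')|\preceq\|W\|_*\|W'\|_*$, where

$$\|W\|_*=\|Wb\|_Z+\int_0^\infty d(s)\,\|W(\cdot-v_1s)b\|_Z\,ds .$$

Let $\mathsf J_nW$ be obtained from $W$ by mollifying at scale $1/n$ and cutting off smoothly at $|y_1|\sim n$. Then $\|\mathsf J_nW-W\|_*\to0$, uniformly on bounded subsets of $C^2_b$. Moreover

$$\mathcal B(\mathsf J_nW,\mathsf J_nW')=\iint K_n(y,y')W(y)\overline{W'(y')}\,dy\,dy',$$

with $K_n$ continuous and compactly supported.

Put $e_k(y_1)=e^{-iky_1}$. By (V), the mean of $\mathcal B(\mathsf J_nV_q,\mathsf J_nV_q)$ in $q_1$ is

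$$\iint K_n(y,y')\,\mathsf C(y-y')\,dy\,dy'=\int\mathcal B(\mathsf J_ne_k,\mathsf J_ne_k)\,d\mu(k).$$

The last integrand is $O(1+k^2)$, uniformly in $n$. Letting $n\to\infty$, we see that the mean of $\mathcal Q_a$ exists and equals $\int\operatorname{Re}\mathcal B(e_k,e_k)\,d\mu(k)$.

*A single harmonic.* Let $W=e_k$ and $\lambda=kv_1$, and omit the argument $W$. Then $U=\int_0^\infty e^{i\lambda s}E_\omega(s)f\,ds$ and $PE_\omega(s)f=0$. Duhamel's formula gives $U=-iR_0(\lambda)p$. By Plancherel's theorem,

$$\operatorname{Re}\mathcal B(e_k,e_k)=2\pi\int a(\xi+\mathbf v/2)\,|\hat p_1(\xi)|^2\,\delta(|\xi|^2+\omega-\lambda)\,\frac{d\xi}{(2\pi)^3}.$$

This is zero for $\lambda\le\omega$. For $\lambda>\omega$ it equals

$$\frac{\rho_k}{8\pi^2}\int_{S^2}a(\rho_k\theta+\mathbf v/2)\,|\hat p_1(\rho_k\theta)|^2\,d\theta .$$

It remains to identify $\hat p_1$ on the sphere. Let $\chi$, in the range of $P$, solve $(\mathcal H-\lambda)\chi=PS_k$, and put $g=ip+(\mathcal H_0-\lambda)\chi$. Then $R_0g=\chi-U$ and $ip=\mathcal WU+\Pi S_k$. Therefore

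$$(1+\mathcal WR_0)g=\Pi S_k+(\mathcal H-\lambda)\chi=S_k ,$$

so $g$ is the function in (1.3). Since $\chi$ is a Schwartz function, $\hat g_1=i\hat p_1$ on the sphere $|\xi|=\rho_k$. Thus $|\hat p_1|=|A(k,\cdot)|$ there, which proves (5.1). ∎
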